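\documentclass{article}
\usepackage{amsmath,amssymb,geometry,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\edges}{\mathsf{E}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title{Kesten's incipient infinite cluster for the FK--Ising model\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that both of Kesten's constructions of the incipient infinite cluster (IIC) converge for the FK--Ising model on $\Z^d$, in every dimension $d\ge2$. The critical measure conditioned on an arm to distance $n\to\infty$ and the supercritical measure conditioned on percolation, with $\beta\searrow\beta_c$, have the same limit. For $d\ge3$ this solves two open problems of Panis. More generally, the same limit arises on conditioning the origin to connect to any distant set, and the graph and its couplings may be changed arbitrarily outside a large box. We give a rate of convergence that is uniform in these choices. As a consequence, the ratio of any odd Ising correlation to the magnetization has a limit at the critical point.

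The proof follows the Markov chain scheme of Kesten, in the form given to it by Chatterjee, Chinmay, Hanson and Sosoe for high-dimensional Bernoulli percolation. The mean-field estimates used there are unavailable in dimension three. We replace them by a mean value inequality for Ising correlations, proved by reflecting a random current inside a bounded region.
\end{abstract}

\section{Introduction}

The FK--Ising model is the dependent percolation process whose connection probabilities are the correlations of the Ising ferromagnet. Its phase transition is continuous in every dimension: this is due to C.~N.~Yang \cite{Y} for $d=2$, to M.~Aizenman and R.~Fern\'andez \cite{AF} for $d\ge4$, and to Aizenman, H.~Duminil-Copin and V.~Sidoravicius \cite{ADS} for $d=3$. Critical clusters are therefore finite, although their mean size is infinite. Little is known about the geometry of the large ones in dimension three, where neither planar nor mean-field methods apply.

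To define the model, call a finite multigraph $G$ with couplings $J_e\in(0,\infty)$ on its edges a \emph{network}. Its FK--Ising measure gives a configuration $\omega$ of open ($\omega_e=1$) and closed ($\omega_e=0$) edges the probability
\[
\phi_G(\omega)\ \propto\ 2^{\#\{\text{open clusters of }\omega\}}\prod_e\big(e^{2J_e}-1\big)^{\omega_e}.
\]
Boundary conditions are imposed by identifying vertices. Let $B(n)=\Z^d\cap[-n,n]^d$, let $\partial B(n)=B(n)\setminus B(n-1)$, and let $\edges(n)$ be the set of nearest-neighbor edges with both endpoints in $B(n)$. The \emph{wired} box is the graph $(B(n),\edges(n))$ with $\partial B(n)$ collapsed to one vertex. With all couplings equal to $\beta$, its measure converges as $n\to\infty$ to a measure $\phi_\beta$ on $\{0,1\}^{\edges(\Z^d)}$. We set
\[
\beta_c=\inf\{\beta:\phi_\beta(0\lra\infty)>0\},\qquad \phi=\phi_{\beta_c}.
\]

The \emph{incipient infinite cluster} is meant to be the measure $\phi$ conditioned on the null event $\{0\lra\infty\}$. For planar Bernoulli percolation, H.~Kesten \cite{K} gave two definitions of this object and proved that they agree. In our setting they read
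\begin{equation}\label{eq:kesten}
\lim_{n\to\infty}\phi(\,\cdot\mid 0\lra\partial B(n))
\qquad\text{and}\qquad
\lim_{\beta\searrow\beta_c}\phi_\beta(\,\cdot\mid0\lra\infty).
\end{equation}
For $d\ge3$, R.~Panis \cite{P} constructed an IIC for the FK--Ising model through a different limit,
\begin{equation}\label{eq:panis}
\lim_{|x|\to\infty}\phi(\,\cdot\mid0\lra x).
\end{equation}
Open problems 1 and 2 of \cite{P} ask for a proof that the two limits in \eqref{eq:kesten} exist and equal \eqref{eq:panis}.

\subsection{Main results}

We solve both problems by showing that the conditioned measure forgets everything far from the origin, including the graph itself. Throughout the paper, $d\ge2$ is arbitrary.

\begin{definition}
A network $G$ is an \emph{$N$-extension} if it contains $(B(N),\edges(N))$ as a subgraph, $J_e=\beta_c$ for all $e\in\edges(N)$, and no other edge of $G$ has an endpoint in $B(N-1)$. A pair $(G,V)$ is \emph{$N$-admissible} if $G$ is an $N$-extension and $V$ is a set of vertices outside $B(N)$ with $\phi_G(0\lra V)>0$. When $V=\{v\}$ we write $(G,v)$.
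\end{definition}

\begin{theorem}\label{thm:main}
There is a probability measure $\nu$ on $\{0,1\}^{\edges(\Z^d)}$ such that, for every cylinder event $E$ and every sequence of $N$-admissible pairs $(G_N,V_N)$,
\[
\lim_{N\to\infty}\phi_{G_N}(E\mid0\lra V_N)=\nu(E).
\]
Moreover, there are $C,c>0$ depending only on $d$ such that, if $2\le L\le N$, the event $E$ depends only on $\edges(L)$, and $(G,V)$ is $N$-admissible, then
\begin{equation}\label{eq:rate}
\big|\phi_G(E\mid0\lra V)-\nu(E)\big|\le C\left(\frac{\log L}{\log N}\right)^{c}.
\end{equation}
\end{theorem}

Taking $E=\{0\lra\partial B(L)\}$ shows that $\nu(0\lra\infty)=1$. The rate \eqref{eq:rate} uses the polynomial one-arm bound \eqref{eq:poly} below, which for $d\ge3$ comes from the recent preprints \cite{EGPS,Pei}. Nothing else in the paper depends on that bound.

Our second result concerns the infinite-volume measures. It identifies $\nu$ with \eqref{eq:panis} and with both limits in \eqref{eq:kesten}.

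\begin{theorem}\label{thm:main2}
For any nonempty sets $V_n\subseteq\Z^d\setminus B(n)$, we have, in the sense of weak convergence,
\[
\lim_{n\to\infty}\phi(\,\cdot\mid0\lra V_n)
=\lim_{n\to\infty}\phi(\,\cdot\mid0\lra\partial B(n))
=\lim_{\beta\searrow\beta_c}\phi_\beta(\,\cdot\mid0\lra\infty)=\nu .
\]
\end{theorem}

There is a counterpart for the spins. Write $\sigma_A=\prod_{x\in A}\sigma_x$. Let $\langle\cdot\rangle_G$ be the zero-field Ising expectation on $G$, and let $\langle\cdot\rangle^+_{\beta,h}$ be the plus state on $\Z^d$ with coupling $\beta$ and field $h\ge0$.

\begin{theorem}\label{thm:spin}
For every finite $A\subseteq\Z^d$ of odd cardinality there is $\kappa_A\in(0,\infty)$ such that, for every sequence of $N$-admissible pairs $(G_N,v_N)$,
\[
\lim_{N\to\infty}\frac{\langle\sigma_A\sigma_{v_N}\rangle_{G_N}}{\langle\sigma_0\sigma_{v_N}\rangle_{G_N}}
=\lim_{(\beta,h)\to(\beta_c,0)}\frac{\langle\sigma_A\rangle^+_{\beta,h}}{\langle\sigma_0\rangle^+_{\beta,h}}=\kappa_A .
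\]
The second limit is taken through arbitrary parameters with $h>0$, or with $h=0$ and $\beta>\beta_c$. If $A$ is a single point, then $\kappa_A=1$.
\end{theorem}

\subsection{Previous results and motivation}

Kesten's proof uses open circuits and Russo--Seymour--Welsh estimates. Such estimates hold for the planar FK--Ising model \cite{DHN}, whose IIC is therefore classical. D.~Basu and A.~Sapozhnikov \cite{BS} removed planarity from the argument for Bernoulli percolation, assuming uniqueness of the infinite cluster and quasi-multiplicativity of connection probabilities. In high dimensions the Bernoulli IIC was first obtained by lace expansion \cite{HJ,HHH}. Among dependent models, Z.~Cai and J.~Ding \cite{CD} treated the Gaussian free field on the metric graph.

Our starting point is the work of S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe \cite{CCHS} on Bernoulli percolation with $d>6$. They let unique spanning clusters of annuli play the part of Kesten's circuits, and they derived the contraction of the resulting chain from a gluing estimate. Because the contraction does not see the target, they could condition on a connection to an arbitrary distant set. We take from them both this plan and the form of Theorem~\ref{thm:main}. Their gluing estimate rests on independence, the BK inequality and the decay $|x|^{2-d}$ of the two-point function, so a different one is needed here.

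For the FK--Ising model with $d\ge3$, the closest result is that of Panis \cite{P}, who proved the existence of \eqref{eq:panis} and of a subcritical version of it. He used the mixing property of random currents of Aizenman and Duminil-Copin \cite{ADC}, which he extended to $d=3$ without a rate. That property concerns currents on $\Z^d$ with point sources at $\beta\le\beta_c$, and neither conditioning in \eqref{eq:kesten} is of this kind. Since then, one-arm probabilities have been estimated by D.~van Engelenburg, C.~Garban, Panis and F.~Severo \cite{EGPS} and by Y.~R.~Pei \cite{Pei}, and currents at a fixed $\beta>\beta_c$ have been studied in \cite{HK,GPPS}. To our knowledge, neither limit in \eqref{eq:kesten} was known to exist in any dimension $d\ge3$.

Two tools come from the random current literature. The second moment argument in Proposition~\ref{prop:two}, and the use of regular scales, are adapted from \cite{ADC}. Folding a current across a hyperplane goes back to Aizenman, Duminil-Copin, V.~Tassion and S.~Warzel \cite{ADTW}, and was developed in \cite{DCP,A3}. Those works fold a graph that is globally symmetric. We fold only a bounded piece of the graph and combine many mirrors. This gives the mean value inequality of Proposition~\ref{prop:mean}, which is the main new ingredient.

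\paragraph{Further questions.} We expect the true rate in \eqref{eq:rate} to be a power of $L/N$. In \cite{CCHS} the connection may also be required to avoid a distant set $D$. Theorem~\ref{thm:main} allows $D$ to be deleted from the graph, which for independent edges is the same thing. It does not cover the variant in which $D$ still influences the measure but may not be used by the connection. Our use of currents also restricts the proof to the cluster weight $q=2$.

\subsection{Outline of the proof}

We work with four scales $m\ll k\ll n\ll N$. Given $\{0\lra V\}$, the annulus between $B(m)$ and $B(k)$ is very likely to have exactly one spanning cluster (Lemma~\ref{lem:unique}). When it does, the configuration in the annulus determines the conditional law inside $B(m)$. That law is again an FK--Ising measure conditioned on a connection, now to a single vertex of a smaller network (Lemma~\ref{lem:decomp}). This is the reason for allowing arbitrary networks: the class is preserved by one step of the chain.

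It then suffices to show that any two such conditioned measures, with single targets beyond scale $N$, have a fixed amount of mass in common on $B(k)$. The gluing lemma (Lemma~\ref{lem:glue}) provides this. It says that, at a constant cost, the target $v$ can be replaced by a point $z$ at scale $n$, whatever the configuration in $B(k)$.

Gluing a connection from $0$ to $z$ onto one from $z$ to $v$ is a second moment computation. It is useful only if $\phi_G(z\lra v)$ is at least of the order of $\phi_G(0\lra v)$ for typical $z$. The difficulty is that $G$ is arbitrary far away, so a priori it could steer the connection along a thin tube that misses most points. The mean value inequality excludes this. A path leaving a polytope must hit one of its faces, and reflection in that face moves the starting point to its mirror image. After $d$ reflections in independent directions, the images fill a positive fraction of a box.

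\section{Preliminaries and definitions}

Section~\ref{sec:notation} collects the known results that we use. In Section~\ref{sec:prep} we fix an event and define the quantity to be contracted, and in Section~\ref{sec:reg} we choose the scales.

\subsection{Notation and standard results}\label{sec:notation}

We write $|x|$ for the sup norm and $\be_1,\dots,\be_d$ for the coordinate vectors. By the Edwards--Sokal coupling, $\langle\sigma_A\rangle_G$ is the $\phi_G$-probability that every cluster contains an even number of points of $A$. We set
\[
\tau_G(x,y)=\langle\sigma_x\sigma_y\rangle_G=\phi_G(x\lra y),\qquad \tau(x,y)=\phi(x\lra y).
\]
The network $G-W$ is obtained by deleting the vertices of $W$. By convention, $\tau_{G-W}(x,y)=0$ if $x$ or $y$ lies in $W$.

The following facts can be found in \cite{Gr,DC}. Conditioning $\phi_G$ on the states of some edges gives the FK--Ising measure of the network in which the closed ones are deleted and the open ones contracted. Adding edges or identifying vertices makes the measure stochastically larger. The FKG inequality gives
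\begin{equation}\label{eq:fkg}
\phi_G(x\lra V)\ge\tau_G(x,y)\,\phi_G(y\lra V).
\end{equation}
The Simon--Lieb inequality \cite{S,Lieb} implies that, for $x\notin W$ and $w\in W$,
\begin{equation}\label{eq:SL}
\tau_G(x,w)\le\sum_{e=\{u,u'\}:\ u\notin W,\ u'\in W}J_e\,\tau_{G-W}(x,u).
\end{equation}
(One may also fix the spins of $W$ to $+1$ and use the concavity of the magnetization \cite{GHS}.)

Let $\theta(n)$ be the probability of $\{0\lra\partial B(n)\}$ in the wired box $B(n)$ at $\beta_c$. It is nonincreasing, and $\tau(0,x)\le\theta(|x|)$. Continuity of the transition \cite{Y,AF,ADS} states that
\begin{equation}\label{eq:cont}
\theta(n)\to0\quad\text{as }n\to\infty.
\end{equation}
For \eqref{eq:rate} only, we use the stronger bound
\begin{equation}\label{eq:poly}
\theta(n)\le Cn^{-c},
\end{equation}
proved in \cite{DHN} for $d=2$, in \cite{EGPS} for $d\ge4$, and in \cite[Theorem 1.2]{Pei} for $d\ge3$.

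Put $g(j)=\tau(0,j\be_1)$. By the Messager--Miracle-Sol\'e inequalities \cite{MMS}, $g$ is nonincreasing. These inequalities and Simon's lower bound \cite{S} also give, for $x\ne0$,
\begin{equation}\label{eq:mms}
g(\|x\|_1)\le\tau(0,x)\le g(|x|),\qquad \tau(0,x)\ge c|x|^{1-d}.
\end{equation}

A \emph{current} on $G$ is a function $\bn$ from the edges to $\{0,1,2,\dots\}$. Its weight is $w(\bn)=\prod_eJ_e^{\bn_e}/\bn_e!$. We view it as a multigraph with $\bn_e$ copies of $e$, and let $\partial\bn$ be the set of vertices of odd degree. With $Z^A=\sum_{\partial\bn=A}w(\bn)$, one has $\langle\sigma_A\rangle_G=Z^A/Z^\varnothing$. We abbreviate $\{x\}\sd\{y\}$ to $xy$. Under $\bP^{A,A'}$, two independent currents with source sets $A$ and $A'$ are sampled proportionally to their weights, and connections refer to their sum. The switching lemma \cite{GHS,A1} says that, for connected $G$ and any event $\Gamma$ depending on the sum,
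\begin{equation}\label{eq:switch}
\tau_G(x,y)\,\bP^{xy,\varnothing}(x\lra z,\ \Gamma)=\tau_G(x,z)\,\tau_G(z,y)\,\bP^{xz,zy}(\Gamma).
\end{equation}

Finally, we record a standard consequence of monotonicity. Let $X_n$ consist of the states of the edges of $\edges(n)$, together with the partition of $B(n)$ induced by the open clusters of the whole configuration.

\begin{lemma}\label{lem:mix}
If $n<N$ and $G$ is an $N$-extension, the laws of $X_n$ under $\phi_G$ and under $\phi$ are within total variation distance $2|B(n)|\,\theta(N-n)$.
\end{lemma}

\begin{proof}
Given the edges outside $\edges(N)$, either measure is the FK--Ising measure of $B(N)$ with some boundary vertices identified. Couple it monotonically with the wired measure, one edge at a time, exploring first the cluster of $\partial B(N)$ in the wired configuration. Once that cluster is found, the edges leaving it are closed in both configurations. The remaining edges then have the same conditional law, and we take them equal. The two values of $X_n$ agree unless the explored cluster meets $B(n)$, which has probability at most $|B(n)|\theta(N-n)$. The triangle inequality finishes the proof.
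\end{proof}

{\bf Constants.} The letters $C,c$ denote positive constants that depend only on $d$ and may change between occurrences. In particular they never depend on the network, the target or the event.

\subsection{Initial preparation}\label{sec:prep}

Fix $L\ge2$ and an event $E$ depending only on $\edges(L)$. For $N\ge L$, let $I_N\subseteq[0,1]$ be the smallest closed interval containing
\[
\big\{\phi_G(E\mid0\lra v):\ (G,v)\text{ is $N$-admissible}\big\},
\]
and let $\Delta_N$ be its length. Only single-vertex targets enter this definition. An $(N+1)$-admissible pair is also $N$-admissible, so the intervals $I_N$ are nested. Our main task is to show that $\Delta_N\to0$.

\subsection{Regular scales}\label{sec:reg}

Define
\[
t_n=\min_{x\in B(2n)}\tau(0,x),\qquad\chi_n=\sum_{x\in B(2n)}\tau(0,x).
\]
We need scales at which the minimum of the two-point function is comparable to its average.

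\begin{lemma}\label{lem:reg}
There is $K=K(d)$ such that, for every integer $r\ge1$, some $n\in[r,Kr^{2d}]$ satisfies
\begin{equation}\label{eq:regular}
\chi_n\le Kn^dt_n.
\end{equation}
\end{lemma}

\begin{proof}
Let $u(j)=j^{d-1/2}g(j)$. By \eqref{eq:mms}, $cj^{1/2}\le u(j)\le j^d$. Let $j$ be the least positive integer with $u(j)>(2dr)^d$. Then $2dr<j\le Cr^{2d}$, and $u(i)\le u(j)$ for all $i\le j$. Put $n=\lfloor j/(2d)\rfloor\ge r$. Every $x\in B(2n)$ has $\|x\|_1\le j$, so $t_n\ge g(j)$. Also
\[
\chi_n\le1+C\sum_{i=1}^ji^{d-1}g(i)\le1+Cu(j)\sum_{i=1}^ji^{-1/2}\le Cj^dg(j)\le Cn^dt_n.\qedhere
\]
\end{proof}

We call $n$ \emph{regular} if \eqref{eq:regular} holds. Given $m$, we choose in turn the least integer $k\ge2m+2$, the least regular integer $n\ge4k+4$, and the least integer $N(m)>n$ such that
\begin{equation}\label{eq:scales}
\theta(k-m-1)\le m^{-3d},\qquad\theta(\lfloor n/4\rfloor)\le k^{-4d},\qquad\theta(N(m)-n)\le n^{-2d}.
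\end{equation}
They exist by \eqref{eq:cont} and Lemma~\ref{lem:reg}. By \eqref{eq:poly}, there is moreover an integer $\lambda=\lambda(d)\ge2$ with
\begin{equation}\label{eq:polyscales}
N(m+1)\le m^\lambda\quad\text{for all }m\ge2.
\end{equation}

Whenever these scales are used we assume $m\ge m_0$, where $m_0$ is a sufficiently large constant depending only on $d$. Since $t_n\ge cn^{1-d}$, Lemma~\ref{lem:mix} shows that for every $N(m)$-extension $G$,
\begin{equation}\label{eq:tv}
\text{the laws of $X_n$ under $\phi_G$ and $\phi$ are within total variation distance $t_n/8$.}
\end{equation}
In particular,
\begin{equation}\label{eq:compare}
\tfrac12\tau(x,y)\le\tau_G(x,y)\le2\tau(x,y)\quad\text{for all }x,y\in B(n).
\end{equation}

\section{Gluing constructions}

In Section~\ref{sec:glue} we show that a distant target can be exchanged for points at scale $n$. In Section~\ref{sec:arm} we show that the arm from the origin is very likely to cross the annulus between scales $m$ and $k$ through its only spanning cluster.

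\subsection{The gluing lemma}\label{sec:glue}

Let $m,k,n$ be as in \eqref{eq:scales}, and set $S=B(n)\setminus B(\lfloor n/2\rfloor)$. We identify a configuration $\eta\in\{0,1\}^{\edges(k)}$ with the event that $\omega=\eta$ on $\edges(k)$.

\begin{lemma}\label{lem:glue}
There is $c>0$ such that, for all $m\ge m_0$, all $N(m)$-admissible pairs $(G,v)$ and all $\eta\in\{0,1\}^{\edges(k)}$,
\[
\phi_G(\eta\mid0\lra v)\ge\frac{c}{\chi_n}\sum_{z\in S}\phi_G(\eta,\ 0\lra z).
\]
\end{lemma}

The proof uses two propositions, neither of which requires criticality. We state them now and prove them after deducing the lemma. The first is the mean value inequality.

\begin{proposition}\label{prop:mean}
Let $n\ge1$ and $\beta>0$. Suppose that a network $G$ contains $(B(n),\edges(n))$, that $J_e=\beta$ on $\edges(n)$, and that no other edge has an endpoint in $B(n-1)$. Then for every vertex $v\notin B(n)$,
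\[
\tau_G(0,v)\le\frac{C}{n^d}\sum_{z\in B(n)}\tau_G(z,v),
\]
where $C$ depends only on $d$.
\end{proposition}

\begin{proposition}\label{prop:two}
For any network $H$, any vertices $x,y$ and any nonempty vertex set $W$,
\begin{gather}
0\le\tau_H(x,y)-\tau_{H-W}(x,y)\le\sum_{w\in W}\tau_H(x,w)\,\tau_H(w,y),\label{eq:delete}\\
\tau_H(x,y)\ge\frac{\big(\min_{w\in W}\tau_H(x,w)\big)\sum_{z\in W}\tau_H(z,y)}{2\max_{w\in W}\sum_{z\in W}\tau_H(w,z)}.\label{eq:second}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
We first prove a Harnack inequality. Let $x\in B(n)$, and apply \eqref{eq:second} in $G$ with $y=v$ and $W=B(n)$. Using \eqref{eq:compare}, then Proposition~\ref{prop:mean} and \eqref{eq:regular}, we find $c_1=c_1(d)>0$ with
\begin{equation}\label{eq:harnack}
\tau_G(x,v)\ge\frac{t_n}{8\chi_n}\sum_{z\in B(n)}\tau_G(z,v)\ge c_1\,\tau_G(0,v).
\end{equation}

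Next we check that conditioning on $\eta$ has little effect on connections from $S$. Let $H$ be obtained from $G$ by deleting the closed edges of $\eta$ and contracting the open ones. We use the same names for the vertices of $G$ and their images, so that $\tau_H(x,y)=\phi_G(x\lra y\mid\eta)$. Removing $B(k)$ from $G$ or from $H$ leaves the same network $G'$. For $y\notin B(k)$, put
\[
s(y)=\beta_c\sum_{u\in\partial B(k+1)}\tau_G(y,u).
\]
Each $u\in\partial B(k+1)$ has at most one neighbor in $B(k)$, and $\tau_{G'}\le\tau_G$. So by \eqref{eq:SL}, both $\tau_G(y,w)$ and $\tau_H(y,w)$ are at most $s(y)$ for all $w\in B(k)$. For $z,y\notin B(k)$, it now follows from \eqref{eq:delete} that $\tau_G(z,y)$ and $\tau_H(z,y)$ both lie between $\tau_{G'}(z,y)$ and $\tau_{G'}(z,y)+|B(k)|s(z)s(y)$.

A point $z\in S$ is at distance at least $n/4$ from $\partial B(k+1)$. Hence $s(z)\le Ck^{d-1}k^{-4d}$ by \eqref{eq:compare} and \eqref{eq:scales}, and
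\begin{equation}\label{eq:perturb}
|\tau_H(z,y)-\tau_G(z,y)|\le Ck^{-2d-1}s(y)\qquad\text{for }z\in S,\ y\notin B(k).
\end{equation}
For $u\in\partial B(k+1)$, the bounds \eqref{eq:fkg}, \eqref{eq:mms} and \eqref{eq:compare} give $\tau_G(u,v)\le Ck^{d-1}\tau_G(0,v)$. Thus $s(v)\le Ck^{2d-2}\tau_G(0,v)$. By \eqref{eq:compare} we also have $\sum_{y\in S}s(y)\le Ck^{d-1}\chi_n$. Insert these two bounds in \eqref{eq:perturb} and use \eqref{eq:harnack}. If $m_0$ is large enough, then for all $z\in S$,
\[
\tau_H(z,v)\ge\frac{c_1}2\,\tau_G(0,v),\qquad\sum_{y\in S}\tau_H(z,y)\le4\chi_n.
\]

Now apply \eqref{eq:second} in $H$, with $x=v$, $y=0$ and $W=S$. This gives
\[
\phi_G(0\lra v\mid\eta)\ge\frac{c_1\,\tau_G(0,v)}{16\chi_n}\sum_{z\in S}\phi_G(0\lra z\mid\eta).
\]
Multiplying by $\phi_G(\eta)/\tau_G(0,v)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Let $\Phi$ consist of the $2d^2$ vectors $\pm\be_i$ and $\pm\be_i\pm\be_j$ with $i\ne j$. For $\alpha\in\Phi$ put $\alpha^\vee=2\alpha/(\alpha\cdot\alpha)$, which is a lattice point of $B(2)$. The main step is the following claim. If $r\ge1$ is an integer, $x+B(4r)\subseteq B(n)$, and $T$ is a proper linear subspace of $\mathbb R^d$, then
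\begin{equation}\label{eq:reflect}
\tau_G(x,v)\le\sum_{\alpha\in\Phi\setminus T}\tau_G(x+r\alpha^\vee,v).
\end{equation}

{\bf Choice of mirrors.} Pick $i$ with $\be_i\notin T$, and set $\gamma_i=\be_i$. For each $j\ne i$, at least one of $\be_i+\be_j$ and $\be_i-\be_j$ lies outside $T$; call it $\gamma_j$. Define
\[
Q=\{y\in\Z^d:\ |\gamma_j\cdot(y-x)|\le r\text{ for }j=1,\dots,d\}\ \subseteq\ x+B(2r).
\]
For $\alpha\in\{\pm\gamma_1,\dots,\pm\gamma_d\}$, let $\Pi_\alpha$ be the hyperplane $\{y:\alpha\cdot(y-x)=r\}$. Let $F_\alpha$ be the set of lattice edges that have both endpoints in $Q$ and are not contained in $\Pi_\alpha$. Let $D_\alpha$ be the set of currents that contain a path from $x$ to $\Pi_\alpha$ using only edges of $F_\alpha$.

A current with sources $xv$ contains a path from $x$ to $v$, and this path leaves $Q$. All edges of $G$ at vertices of $Q$ are lattice edges, and a lattice step changes each $\gamma_j\cdot y$ by at most one. Stopping the path at its first visit to one of the $2d$ hyperplanes, we see that the current belongs to some $D_\alpha$. Therefore \eqref{eq:reflect} will follow, on dividing by $Z^\varnothing$, from
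\begin{equation}\label{eq:oneface}
\sum_{\partial\bn=xv,\ \bn\in D_\alpha}w(\bn)\le Z^{\{x+r\alpha^\vee,\,v\}}.
\end{equation}

{\bf Folding.} Fix $\alpha$ and write $F=F_\alpha$. The reflection in $\Pi_\alpha$ is
\[
Ry=y+\big(r-\alpha\cdot(y-x)\big)\alpha^\vee .
\]
It is an automorphism of $\Z^d$ that preserves sup-norm distances, and $Rx=x+r\alpha^\vee$. Hence $RQ\subseteq Rx+B(2r)\subseteq B(n)$, and all edges of $F\cup RF$ belong to $G$ and have coupling $\beta$. The sets $F$ and $RF$ are disjoint, since they lie on opposite sides of $\Pi_\alpha$ and contain no edge of $\Pi_\alpha$.

For a current $\bn$, let $\bn'$ be its restriction to the edges outside $F\cup RF$. Define the folded current on $F$ by $\bfm_e=\bn_e+\bn_{Re}$. Then
\[
w(\bn)=w(\bn')\prod_{e\in F}\frac{\beta^{\bfm_e}}{\bfm_e!}\binom{\bfm_e}{\bn_e}.
\]
Let $\cM$ be the multigraph with $\bfm_e$ labeled copies of each $e\in F$. The total weight of the currents with prescribed $\bn'$, prescribed $\bfm$ and source set $A$ is thus $w(\bn')\prod_e\beta^{\bfm_e}/\bfm_e!$ times the number of edge subsets $\cN\subseteq\cM$ satisfying
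\begin{equation}\label{eq:sources}
\partial\bn'\sd\partial\cN\sd R\big(\partial(\cM\setminus\cN)\big)=A.
\end{equation}

Suppose that $\cM$ contains a self-avoiding path $\pi$ from $x$ to some $y\in\Pi_\alpha$, as it does when $\bn\in D_\alpha$. Choose $\pi$ as a function of $\cM$. The involution $\cN\mapsto\cN\sd\pi$ changes both $\partial\cN$ and $\partial(\cM\setminus\cN)$ by $\{x,y\}$. Since $Ry=y$, it changes the left side of \eqref{eq:sources} by $\{x,Rx\}$. So \eqref{eq:sources} has equally many solutions for $A=\{x,v\}$ and for $A=\{Rx,v\}$. Summing over $\bn'$ and over all such $\bfm$ proves \eqref{eq:oneface}, and with it \eqref{eq:reflect}. No symmetry of $G$ outside $B(n)$ was needed, because $\bn'$ was left untouched.

{\bf Iteration.} We may assume $n\ge2d+2$, since otherwise the term $z=0$ suffices. Let $\ell=\lfloor n/(2d+2)\rfloor$ and fix $r_1,\dots,r_d\in\{1,\dots,\ell\}$. Apply \eqref{eq:reflect} $d$ times. At step $j$ we take $r=r_j$, the point $x=\sum_{i<j}r_i\alpha_i^\vee$, and $T=\operatorname{span}(\alpha_1,\dots,\alpha_{j-1})$, where $\alpha_1,\dots,\alpha_{j-1}$ are the earlier summation variables. This is allowed because $x\in B(2(d-1)\ell)$. We obtain
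\[
\tau_G(0,v)\le\sum_{\substack{\alpha_1,\dots,\alpha_d\in\Phi\\ \text{linearly independent}}}\tau_G\Big(\sum_{j=1}^dr_j\alpha_j^\vee,\ v\Big).
\]
For each such tuple, $(r_1,\dots,r_d)\mapsto\sum_jr_j\alpha_j^\vee$ is an injection of $\{1,\dots,\ell\}^d$ into $B(n)$. Averaging over $(r_1,\dots,r_d)$ gives
\[
\tau_G(0,v)\le(2d^2)^d\,\ell^{-d}\sum_{z\in B(n)}\tau_G(z,v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
We may assume that $H$ is connected. Indeed, \eqref{eq:delete} concerns only the component of $x$, and the right side of \eqref{eq:second} vanishes unless $x$, $y$ and $W$ lie in one component.

For a vertex set $W'$, let $\fC(W')$ be the set of vertices connected to $W'$ in the sum of two currents. On $\{\fC(W')=D\}$, both currents vanish on the edges leaving $D$, and the event does not depend on the edges of $H-D$. Summing over the currents on $H-D$, and then over $D$, gives
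\begin{multline}\label{eq:cluster}
\tau_H(x,y)\,\tau_H(x',y')\,\bP^{xy,x'y'}\big(x,y,x',y'\notin\fC(W')\big)\\
=\bE^{\varnothing,\varnothing}\big[\tau_{H-\fC(W')}(x,y)\,\tau_{H-\fC(W')}(x',y')\big].
\end{multline}
With $W'=W$ and $x'=y'=x$, this and monotonicity show that
\[
\tau_H(x,y)\,\bP^{xy,\varnothing}(x\not\lra W)\le\tau_{H-W}(x,y)\le\tau_H(x,y).
\]
By \eqref{eq:switch} and a union bound, $\tau_H(x,y)\bP^{xy,\varnothing}(x\lra W)\le\sum_{w\in W}\tau_H(x,w)\tau_H(w,y)$. This proves \eqref{eq:delete}.

For \eqref{eq:second} we need the bound
\begin{multline}\label{eq:threept}
\tau_H(x,y)\,\bP^{xy,\varnothing}(x\lra z,\ x\lra w)\\
\le\tau_H(x,z)\tau_H(z,w)\tau_H(w,y)+\tau_H(x,w)\tau_H(w,z)\tau_H(z,y).
\end{multline}
It is due to Aizenman and Duminil-Copin \cite[Appendix A]{ADC}; we recall the argument since we need it on a general network. Define the $[0,1]$-valued variables
\[
Y_1=\frac{\tau_{H-\fC(\{w\})}(x,z)}{\tau_H(x,z)},\qquad Y_2=\frac{\tau_{H-\fC(\{w\})}(z,y)}{\tau_H(z,y)}.
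\]
Since $1-Y_1Y_2\le(1-Y_1)+(1-Y_2)$, the identities \eqref{eq:cluster} and \eqref{eq:switch} yield
\begin{align*}
\bP^{xz,zy}(z\lra w)&\le\bP^{xz,\varnothing}(z\lra w)+\bP^{zy,\varnothing}(z\lra w)\\
&=\frac{\tau_H(x,w)\tau_H(w,z)}{\tau_H(x,z)}+\frac{\tau_H(z,w)\tau_H(w,y)}{\tau_H(z,y)}.
\end{align*}
Multiplying by $\tau_H(x,z)\tau_H(z,y)$ and using \eqref{eq:switch} once more gives \eqref{eq:threept}.

Now let $Y=\sum_{z\in W}\mathbf 1\{x\lra z\}/\tau_H(x,z)$ and $\Sigma=\sum_{z\in W}\tau_H(z,y)$. By \eqref{eq:switch}, $\tau_H(x,y)\bE^{xy,\varnothing}[Y]=\Sigma$. By \eqref{eq:threept},
\[
\tau_H(x,y)\,\bE^{xy,\varnothing}[Y^2]\le2\sum_{w\in W}\frac{\tau_H(w,y)}{\tau_H(x,w)}\sum_{z\in W}\tau_H(w,z)
\le2\Sigma\,\frac{\max_{w}\sum_{z}\tau_H(w,z)}{\min_w\tau_H(x,w)}.
\]
The inequality $\bE[Y]^2\le\bE[Y^2]$ now gives \eqref{eq:second}.
\end{proof}

\subsection{The open arm from $0$ in an annulus}\label{sec:arm}

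For $k\ge m+2$, let $Ann(m,k)$ be the graph with vertex set $B(k)\setminus B(m-1)$ and edge set $\edges(k)\setminus\edges(m)$. An open cluster of this graph is \emph{spanning} if it meets both $\partial B(m)$ and $\partial B(k)$. Let $U_{m,k}$ be the event that there is exactly one spanning cluster.

\begin{lemma}\label{lem:unique}
Let $m\ge1$ and $m+2\le k\le N$. For every $N$-admissible pair $(G,V)$,
\begin{equation}\label{eq:unique}
\phi_G(U_{m,k}^c\mid0\lra V)\le Cm^{d-1}\,\theta(k-m-1)\sum_{u\in\partial B(m)}\frac1{\tau_G(0,u)}.
\end{equation}
If $m\ge m_0$, and $k$ and $N=N(m)$ are as in \eqref{eq:scales}, the right side is at most $C/m$.
\end{lemma}

\begin{proof}
We explore from $V$ towards the origin. First reveal all edges outside $\edges(k)$. Then repeat the following step. Take the first vertex of $\partial B(k)$, in a fixed order, that is joined to $V$ by revealed open edges and whose cluster in $Ann(m,k)$ has not been revealed. Reveal this cluster, that is, all edges of $Ann(m,k)$ that touch it. We stop with \emph{success} as soon as a spanning cluster is revealed, and with \emph{failure} if no eligible vertex remains.

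Success implies $V\lra\partial B(m)$. Conversely, suppose that the exploration fails and that there is an open path from $V$ to $B(m)$, stopped at its first visit to $B(m)$. Each of its excursions into the annulus starts on $\partial B(k)$. By induction along the path, each lies in a revealed cluster. The cluster of the last excursion is spanning, a contradiction. So success is exactly the event $\{V\lra\partial B(m)\}$. By \eqref{eq:fkg}, its probability is at most
\begin{equation}\label{eq:success}
\phi_G(0\lra V)\sum_{u\in\partial B(m)}\tau_G(0,u)^{-1}.
\end{equation}

On $U_{m,k}^c\cap\{0\lra V\}$, the exploration succeeds and the unrevealed edges of the annulus contain an open path from $\partial B(m)$ to $\partial B(k)$. Condition on a successful exploration and on the edges of $\edges(m)$. No unrevealed edge of the annulus touches a revealed cluster. The law of these edges is therefore the FK--Ising measure of a subgraph of $Ann(m,k)$, with identifications only among vertices of $\partial B(m)\cup\partial B(k)$. It is dominated by the measure on the whole annulus with all these vertices identified.

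Let $H$ be the annulus with $\partial B(m)$ collapsed to a vertex $a$ and $\partial B(k)$ collapsed to another vertex $a'$. Identifying $a$ with $a'$ changes the number of clusters by $0$ or $1$, so it changes probabilities by at most a factor $2$. By \eqref{eq:SL} with $W=\{a\}$, the conditional probability of a second crossing is at most
\[
2\tau_H(a',a)\le2\beta_c\sum_{u\in\partial B(m+1)}\tau_{H-\{a\}}(a',u)\le Cm^{d-1}\theta(k-m-1).
\]
The last step holds because $H-\{a\}$ is a subnetwork of the wired box $B(k)$. Together with \eqref{eq:success} this proves \eqref{eq:unique}.

For the scales \eqref{eq:scales}, the sum in \eqref{eq:unique} is at most $Cm^{2d-2}$, by \eqref{eq:mms} and \eqref{eq:compare}. This gives the last assertion.
\end{proof}

\section{Decomposition at an annulus}

We now carry out one step of the chain, from scale $N(m)$ down to scale $m$. Recall the event $E$ and the intervals $I_N$ of Section~\ref{sec:prep}. For a partition $\xi$ of $\partial B(m)$, let $B(m)^\xi$ be the box $B(m)$ with couplings $\beta_c$ and with each class of $\xi$ collapsed to a vertex.

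\begin{lemma}\label{lem:decomp}
Let $m>\max(L,m_0)$, and let $k$ be as in \eqref{eq:scales}. There is a function $f:\{0,1\}^{\edges(k)}\to I_{m-1}$ such that, for every $N(m)$-admissible pair $(G,V)$,
\[
\Big|\phi_G(E\mid0\lra V)-\sum_\eta f(\eta)\,\phi_G(\eta\mid0\lra V)\Big|\le\frac Cm .
\]
\end{lemma}

\begin{proof}
On $U_{m,k}$, let $\xi$ be the partition of $\partial B(m)$ induced by the open clusters of $Ann(m,k)$, and let $b$ be the class of the spanning cluster. Define
\[
f=\phi_{B(m)^\xi}(E\mid0\lra b).
\]
The pair $(B(m)^\xi,b)$ is $(m-1)$-admissible, so $f\in I_{m-1}$. Off $U_{m,k}$, let $f$ be the left endpoint of $I_{m-1}$. This function does not depend on $(G,V)$.

Condition on all edges outside $\edges(m)$, and suppose that $U_{m,k}$ occurs. Of the annulus clusters that meet $\partial B(m)$, only the spanning one can touch an edge outside $\edges(k)$. Those edges thus create no further connections between classes of $\xi$, and the conditional law on $\edges(m)$ is $\phi_{B(m)^\xi}$. Moreover, $0\lra V$ holds if and only if $0\lra b$ in $B(m)^\xi$ and the spanning cluster is joined to $V$ off $\edges(m)$. The second condition is determined by the conditioning. Therefore
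\[
\phi_G\big(E\cap U_{m,k}\cap\{0\lra V\}\big)=\phi_G\big[f\,\mathbf 1_{U_{m,k}}\mathbf 1_{\{0\lra V\}}\big].
\]
Since $|\mathbf 1_E-f|\le1$, the result follows from Lemma~\ref{lem:unique}.
\end{proof}

The next lemma reduces all three theorems to one estimate, which we check in Section~\ref{sec:chain}.

\begin{lemma}\label{lem:given}
Suppose there is $c_*\in(0,1/4]$, depending only on $d$, such that for all $m\ge m_0$ and any two $N(m)$-admissible pairs $(G_1,v_1)$ and $(G_2,v_2)$,
\begin{equation}\label{eq:doeblin}
\sum_{\eta\in\{0,1\}^{\edges(k)}}\ \min_{i=1,2}\phi_{G_i}(\eta\mid0\lra v_i)\ge c_*.
\end{equation}
Then Theorems~\ref{thm:main}, \ref{thm:main2} and \ref{thm:spin} hold.
\end{lemma}

\begin{proof}
{\bf Theorem~\ref{thm:main}.} By \eqref{eq:doeblin}, the two conditioned laws of $\eta$ are within total variation distance $1-c_*$. The function $f$ of Lemma~\ref{lem:decomp} takes values in an interval of length $\Delta_{m-1}$. Hence, for $m>\max(L,m_0)$,
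\begin{equation}\label{eq:contract}
\Delta_{N(m)}\le(1-c_*)\Delta_{m-1}+C/m.
\end{equation}
The sequence $\Delta_N$ is nonincreasing, and letting $m\to\infty$ shows that its limit is $0$. Let $\nu(E)$ be the unique point of $\bigcap_NI_N$. For a general target we apply Lemma~\ref{lem:decomp} again: every $N(m)$-admissible pair $(G,V)$ satisfies
\begin{equation}\label{eq:general}
|\phi_G(E\mid0\lra V)-\nu(E)|\le\Delta_{m-1}+C/m.
\end{equation}
This proves the convergence. The limits $\nu(E)$ form a consistent family of distributions on finite sets of edges, so they define a probability measure $\nu$.

For the rate, put $a_j=\max(L,m_0)^{\lambda^j}$, so that $a_j\ge2^j$. By \eqref{eq:polyscales} and \eqref{eq:contract} with $m=a_j+1$,
\[
\Delta_{a_{j+1}}\le(1-c_*)\Delta_{a_j}+C2^{-j}.
\]
As $c_*\le1/4$, this gives $\Delta_{a_j}\le C(1-c_*)^j$. If $a_{j+1}\le N<a_{j+2}$, then \eqref{eq:general} with $m=a_j+1$ bounds the left side of \eqref{eq:rate} by $C(1-c_*)^j$, while $\lambda^j\ge c\log N/\log L$. This proves \eqref{eq:rate} for $N\ge a_1$. For $N<a_1$ it holds after increasing $C$.

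{\bf Theorem~\ref{thm:main2}.} Let $\varepsilon_N$ be the supremum of $|\phi_G(E\mid0\lra V)-\nu(E)|$ over $N$-admissible pairs. By \eqref{eq:general}, $\varepsilon_N\to0$.

Let $V\subseteq\Z^d\setminus B(N)$ be nonempty, and let $G_M$ be the box $B(M)$ at $\beta_c$ without identifications. For large $M$, the pair $(G_M,V\cap B(M))$ is $N$-admissible. The event $\{0\lra V\}$ is determined by $\edges(r)$ unless $0\lra\partial B(r)$, which has probability at most $\theta(r)$ under $\phi$ and under each $\phi_{G_M}$ with $M\ge r$. By Lemma~\ref{lem:mix} and \eqref{eq:cont} we may thus let $M\to\infty$, to get $|\phi(E\mid0\lra V)-\nu(E)|\le\varepsilon_N$. This gives the first two limits.

For the third, fix $N$ and set
\[
\delta=\delta(N,\beta)=|\edges(N)|\cdot\Big|\log\frac{e^{2\beta}-1}{e^{2\beta_c}-1}\Big|.
\]
Changing the couplings on $\edges(N)$ from $\beta$ to $\beta_c$ multiplies the weight of each configuration by a factor in $[e^{-\delta},e^\delta]$. It therefore multiplies any ratio of two probabilities by a factor in $[e^{-2\delta},e^{2\delta}]$. For $N<r<M$, this change turns the wired box $B(M)$ at $\beta$, with target $\partial B(r)$, into an $N$-admissible pair. Letting $M\to\infty$, we get
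\[
|\phi_\beta(E\mid0\lra\partial B(r))-\nu(E)|\le\varepsilon_N+e^{2\delta}-1\qquad\text{for all }r>N.
\]
For $\beta>\beta_c$, let $r\to\infty$ to obtain the same bound for $\phi_\beta(E\mid0\lra\infty)$. Now let $\beta\searrow\beta_c$, so that $\delta\to0$, and then let $N\to\infty$.

{\bf Theorem~\ref{thm:spin}.} Fix $m$ with $A\subseteq B(m-1)$, and let $(G,v)$ be $N$-admissible with $N>m$. Condition on the edges outside $\edges(m)$. Let $\xi$ be the partition of $\partial B(m)$ that they induce, and let $b$ be the class that they join to $v$. If there is no such class, the cluster of $v$ misses $A\cup\{0\}$, and the configuration contributes to neither $\langle\sigma_A\sigma_v\rangle_G$ nor $\langle\sigma_0\sigma_v\rangle_G$. The Edwards--Sokal coupling therefore gives
\[
\frac{\langle\sigma_A\sigma_v\rangle_G}{\langle\sigma_0\sigma_v\rangle_G}=\phi_G[\,Y\mid0\lra v\,],\qquad
Y=\frac{\langle\sigma_A\sigma_b\rangle_{B(m)^\xi}}{\langle\sigma_0\sigma_b\rangle_{B(m)^\xi}}.
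\]
The variable $Y$ takes values in a finite set of positive numbers that depends only on $A$ and $m$.

As in Lemma~\ref{lem:decomp}, on $U_{m,k}\cap\{0\lra v\}$ the variable $Y$ equals a fixed function of the edges of $Ann(m,k)$. Extend that function by $0$ off $U_{m,k}$. Its conditional expectation converges as $N\to\infty$, by Theorem~\ref{thm:main}, to a value that does not depend on the pairs. Since $\tau_G(0,u)\ge(\tanh\beta_c)^{dm}$ on $\partial B(m)$, the error \eqref{eq:unique} tends to $0$ as $k\to\infty$, uniformly in $N\ge k$ and $(G,v)$. This proves that the first limit exists, uniformly over admissible pairs, and that $\kappa_A\in(0,\infty)$.

Moving the origin to $x$ turns an $N$-admissible pair into an $(N-|x|)$-admissible one, so $\kappa_{\{x\}}\kappa_{\{-x\}}=1$. The symmetry $y\mapsto-y$ gives $\kappa_{\{x\}}=\kappa_{\{-x\}}$. Hence $\kappa_{\{x\}}=1$.

Finally, take the wired box $B(M)$ at $\beta$, call its boundary vertex $v$, and if $h>0$ join every other vertex to $v$ by an edge of coupling $h$. In this network $\langle\sigma_A\sigma_v\rangle\to\langle\sigma_A\rangle^+_{\beta,h}$ as $M\to\infty$. Fix $N<M$. Deleting the added edges at the vertices of $B(N)$ changes each correlation by at most $h|B(N)|$, since the derivative of a correlation in a coupling is a covariance of two signs. Resetting the couplings on $\edges(N)$ to $\beta_c$ then changes ratios of correlations by a factor in $[e^{-2\delta},e^{2\delta}]$, and produces an $N$-admissible pair.

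Letting $M\to\infty$, then $(\beta,h)\to(\beta_c,0)$, and then $N\to\infty$ proves the second limit, provided that $h/\langle\sigma_0\rangle^+_{\beta,h}\to0$. To see this, compare with the box $G_r$ in the field $h$. By Griffiths' inequality, for each fixed $r$,
\[
\langle\sigma_0\rangle^+_{\beta,h}\ge h\Big(\sum_{x\in B(r)}\tau_{G_r}(0,x)+o(1)\Big)\qquad\text{as }(\beta,h)\to(\beta_c,0).
\]
The sum tends to $\sum_x\tau(0,x)$ as $r\to\infty$, and this is infinite by \eqref{eq:mms}.
\end{proof}

\section{The Markov chain argument}\label{sec:chain}

It remains to verify \eqref{eq:doeblin}. In \cite{K,CCHS}, contraction comes from two-sided bounds on the transition kernels, through a lemma of Hopf. Our kernels are already normalized, so Doeblin's one-sided condition is enough, and this is what the gluing lemma supplies.

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:main2} and \ref{thm:spin}]
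Let $m\ge m_0$, and let $(G_1,v_1)$ and $(G_2,v_2)$ be $N(m)$-admissible. Fix $z\in S$. As $\eta$ varies, the events $\{\eta,\ 0\lra z\}$ are disjoint, and each is determined by $X_n$. By \eqref{eq:tv},
\[
\sum_\eta\big|\phi_{G_i}(\eta,\ 0\lra z)-\phi(\eta,\ 0\lra z)\big|\le t_n/4,\qquad i=1,2.
\]
Consequently,
\[
\sum_\eta\min_{i=1,2}\phi_{G_i}(\eta,\ 0\lra z)\ge\tau(0,z)-t_n/2\ge t_n/2.
\]
We sum this over the at least $n^d$ points of $S$. Lemma~\ref{lem:glue} and the regularity \eqref{eq:regular} of $n$ give
\[
\sum_\eta\min_{i=1,2}\phi_{G_i}(\eta\mid0\lra v_i)
\ge\frac c{\chi_n}\sum_{z\in S}\sum_\eta\min_{i=1,2}\phi_{G_i}(\eta,\ 0\lra z)
\ge\frac{c\,n^dt_n}{2\chi_n}\ge\frac c{2K}.
\]
So \eqref{eq:doeblin} holds with $c_*=\min\{c/(2K),1/4\}$, and the three theorems follow from Lemma~\ref{lem:given}.
\end{proof}

\end{document}
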